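\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[margin=30truemm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calT}{\mathcal{T}}

\title{Doubly exponential degree bounds for Hilbert's 17th problem and the Positivstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We bound the degrees needed in sum-of-squares certificates, independently of the coefficients of the input.
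The best general bound known so far for Hilbert's 17th problem, due to Lombardi, Perrucci, and Roy, is a tower of five exponentials.
We first prove that a nonnegative polynomial of degree $d$ in $n$ variables is a sum of squares of rational functions with a common denominator of degree at most $d^{6\cdot 2^n}$.
In particular, the degree is polynomial in $d$ for every fixed $n$, as Hilbert showed for $n=2$.
The proof rests on the signatures of truncated moment matrices, which obey the rules of the Witt ring up to a small additive error.
We then use an exact penalty to pass to systems of $s$ polynomial inequalities, and obtain the bound $(sd)^{2^{O(n)}}$ for the Positivstellensatz and the real Nullstellensatz.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $f\in\bbR[x_1,\dots,x_n]$ be nonnegative on $\bbR^n$.
A \emph{multiplier} for $f$ is a nonzero sum of squares $\sigma$ such that $\sigma f$ is also a sum of squares.
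It exhibits $f=\sigma\cdot(\sigma f)/\sigma^2$ as a sum of squares of rational functions with denominator $\sigma$.
Artin~\cite{Artin} solved Hilbert's 17th problem by proving that a multiplier always exists.
More generally, the Positivstellensatz of Krivine~\cite{Krivine} and Stengle~\cite{Stengle} states that if a polynomial $h$ vanishes on $\{x\in\bbR^n\mid g_1(x)\ge0,\dots,g_s(x)\ge0\}$, then
\begin{equation}
h^{2N}+\sum_{J\subseteq\{1,\dots,s\}}\sigma_J\prod_{j\in J}g_j=0 \label{eq:psatz}
\end{equation}
for a positive integer $N$ and sums of squares $\sigma_J$.

Our subject is the quantitative form of these theorems.
We ask how large the degrees must be in terms of $n$, $s$, and the degree $d$ of the input alone.

For $n=2$, Hilbert~\cite{Hilbert} found multipliers of degree $O(d^2)$ in 1893.
Bounds on real curves and surfaces were obtained more recently in \cite{BSV,BSSV}.
Much less is known in higher dimension.
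Artin's proof gives no bound, and the early effective versions, which are reviewed in \cite{LPR}, give bounds that are not elementary recursive.
The best bound known to us is that of Lombardi, Perrucci, and Roy~\cite{LPR}, namely
\begin{equation*}
2^{2^{2^{d^{4^n}}}}
\end{equation*}
for Hilbert's 17th problem, together with a tower of the same height for \eqref{eq:psatz}.
In the other direction, multipliers of degree linear in $n$ can be necessary~\cite{BGP}, and \eqref{eq:psatz} can require degree exponential in $n$~\cite{GV}.
To our knowledge, it has remained open for every fixed $n\ge3$ whether a bound polynomial in $d$ exists.
It has also remained open whether certificates can match the doubly exponential complexity of cylindrical algebraic decomposition.

Prescribing the multiplier does not help.
For a positive definite form, a power of $\sum_i x_i^2$ is a multiplier, but the exponent depends on the coefficients~\cite{Reznick}.
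For forms with zeros, every power may fail.
Nishijima~\cite[Lemma~5.3 and Theorem~5.4]{Nishijima} showed that this happens for the quartics that express copositivity over positive semidefinite cones of order at least $5$.
His proof moves certificates from one problem to another in three steps.
He adds a penalty term that forces the desired inequality, substitutes into a certificate for the penalized polynomial, and extracts an extreme homogeneous component, the last step as in \cite{LV}.
He uses these steps to rule out certificates.
We use them to construct certificates of controlled degree.

This paper has two main results.
First, we prove in Theorem~\ref{thm:H17} that every nonnegative polynomial of degree at most $d$ in $n$ variables has a multiplier of degree at most
\begin{equation*}
d^{\,6\cdot2^n}.
\end{equation*}
This answers both questions above affirmatively.
Second, we prove in Theorem~\ref{thm:psatz} that all terms in \eqref{eq:psatz} can be taken of degree at most $(sd)^{2^{O(n)}}$.
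The penalty method is what leads from the first result to the second: it replaces an uncontrolled multiplier by a power of $h$.

The first result needs a different tool.
If no certificate of degree $2D$ exists, then duality provides a linear functional that is positive on the squares of polynomials of degree at most $D$.
This functional assigns a normalized signature to every symmetric matrix polynomial.
A congruence of degree $e$ between matrices of order $m$ changes this number by only $O(mne/D)$.
Along a chain of congruences these errors add, whereas degrees tend to multiply when explicit certificates are composed.
Moreover, averaging exponentially many estimates costs nothing.

Several ingredients are classical or have close relatives.
The dual description of multipliers, and its combination with dimension counts, appear in \cite{BGP,BSV}.
Neglecting a subspace of small relative codimension is familiar from the rank metric; see, e.g., \cite{EG}.
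Section~\ref{sec:matrix} is modeled on Milnor's exact sequence for the Witt ring of a rational function field~\cite{Lam}, and it uses the symmetric linearization of a matrix polynomial~\cite{GLR}.
Section~\ref{sec:H17} uses Pfister forms~\cite{Lam}, Hermite's quadratic forms, and Thom's lemma~\cite{CR}.
The last two are also central in \cite{LPR}.

The remaining sections are arranged as follows.
Section~\ref{sec:prelim} fixes notation and introduces truncated signatures.
Section~\ref{sec:matrix} estimates them for matrix polynomials whose determinant has no sign-changing factor.
Section~\ref{sec:H17} treats Hilbert's 17th problem, and Section~\ref{sec:psatz} treats the Positivstellensatz.
Section~\ref{sec:remark} discusses what is left open.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Terminology}
Throughout, $n\ge1$ and $P=\bbR[x_1,\dots,x_n]$.
Degree means total degree, and $P_D$ is the space of polynomials in $P$ of degree at most $D$.
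Bold uppercase letters denote matrices.
The degree of a matrix over $P$ is the largest degree of an entry.
The degree of a $P$-linear map between free modules with fixed bases is the degree of its matrix.
The signature of a real symmetric bilinear form, written $\sig$, is the number of positive eigenvalues minus the number of negative ones.
An element of a ring is \emph{regular} if multiplication by it is injective.

We use the following standard alternative.
\begin{lemma}\label{lem:alt}
Let $A$ be a commutative $\bbR$-algebra, $V\subseteq A$ a nonzero finite-dimensional subspace, and $a_1,\dots,a_k\in A$.
Then either $\sum_i a_i\sum_j q_{ij}^2=0$ for some $q_{ij}\in V$ that are not all zero, or there is a linear functional $\lambda$ on $A$ such that $\lambda(a_iq^2)>0$ for all $i$ and all $q\in V\setminus\{0\}$.
\end{lemma}
\begin{proof}
Fix a norm on $V$.
The convex hull of the elements $a_iq^2$ with $\lVert q\rVert=1$ is a compact subset of a finite-dimensional space.
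It either contains $0$ or is strictly separated from $0$.
\end{proof}

\subsection{Semidefinite Irreducible Polynomials}
A polynomial is \emph{semidefinite} if it does not take both positive and negative values.

\begin{lemma}\label{lem:sign}
\begin{enumerate}[(i)]
\item If an irreducible polynomial $\pi$ is not semidefinite, then it divides every polynomial that vanishes on its real zeros.
\item Every irreducible factor of a squarefree nonnegative polynomial is semidefinite.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the sign-changing criterion~\cite[Theorem~4.5.1]{BCR}.
For (ii), let $\pi F$ be squarefree and nonnegative with $\pi$ irreducible.
Its gradient vanishes at every real zero of $\pi$.
If $\pi$ were not semidefinite, it would divide $F\,\partial\pi/\partial x_i$ for every $i$, which is impossible.
\end{proof}

For $d\ge2$, let $L(n,d)$ be the least integer $L\ge d$ with the following property:
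\begin{quote}
every semidefinite irreducible polynomial $\pi$ of degree at most $d$ in $n$ variables divides a sum $q_0^2+\dots+q_r^2$ in which $\deg q_i\le L$ for all $i$ and $\pi\nmid q_0$.
\end{quote}
If there is no such integer, we put $L(n,d)=\infty$.
The function $L$ is nondecreasing in $d$.
A semidefinite irreducible polynomial has even degree at least $2$.
In one variable it is a real multiple of $(x-a)^2+b^2$ with $b\ne0$, so
\begin{equation}
L(1,d)=d. \label{eq:base}
\end{equation}

\subsection{Truncated Signatures}
Let $D$ be a positive integer.
For a real-valued symmetric $\bbR$-bilinear form $\beta$ on $P^m$, we define its \emph{truncated signature} by
\begin{equation*}
\sig_D(\beta)=\frac{\sig\bigl(\beta|_{(P_D)^m}\bigr)}{\dim P_D}.
\end{equation*}
It is additive on orthogonal sums, it satisfies $\sig_D(-\beta)=-\sig_D(\beta)$, and its absolute value is at most $m$.
All error terms in this paper come from the next lemma.

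\begin{lemma}\label{lem:cong}
Let $\beta,\beta'$ be symmetric $\bbR$-bilinear forms on $P^m$, and let $C,C'\colon P^m\to P^m$ be injective $P$-linear maps of degree at most $e$.
If $\beta(Cp,Cq)=\beta'(C'p,C'q)$ for all $p,q\in P^m$, then
\begin{equation*}
\lvert\sig_D(\beta)-\sig_D(\beta')\rvert\le\frac{2mne}{D}.
\end{equation*}
\end{lemma}
\begin{proof}
The claim is trivial if $e>D$.
Otherwise,
\begin{equation*}
\frac{\dim P_{D-e}}{\dim P_D}=\prod_{i=1}^n\Bigl(1-\frac{e}{D+i}\Bigr)\ge1-\frac{ne}{D}.
\end{equation*}
Hence the images of $(P_{D-e})^m$ under $C$ and $C'$ are subspaces of $(P_D)^m$ of codimension at most $(mne/D)\dim P_D$.
The restrictions of $\beta$ and $\beta'$ to these subspaces are isometric.
Restriction to a subspace of codimension $c$ lowers each of the two indices of inertia by a number between $0$ and $c$, so it changes the signature by at most $c$.
\end{proof}

Let $A$ be a commutative $P$-algebra that is free of rank $r$, with a fixed basis, and let $\lambda\colon A\to\bbR$ be any $\bbR$-linear functional.
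For a symmetric $m\times m$ matrix $\bm G$ over $A$, we write $\sig_D(\lambda;\bm G)$ for the truncated signature of the form $(p,q)\mapsto\lambda(p^\top\bm Gq)$ on $A^m=P^{rm}$.
Elements of $A$ are regarded as $1\times1$ matrices.
If $\bm K$ is a real symmetric matrix, then diagonalizing it gives
\begin{equation}
\sig_D(\lambda;\bm K)=\sig(\bm K)\sig_D(\lambda;1). \label{eq:constant}
\end{equation}
An injective $P$-linear map on $P^m$ extends to an injective map of the same degree on $A^m$.
Thus Lemma~\ref{lem:cong} applies to congruences between $m\times m$ matrices over $P$, with $rm$ in place of $m$.

\section{Truncated Signatures of Symmetric Matrix Polynomials}\label{sec:matrix}
In this section, we show that \eqref{eq:constant} remains approximately true for a matrix polynomial whose determinant has only semidefinite irreducible factors.
We begin with two algebraic lemmas.

\begin{lemma}\label{lem:hankel}
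Let $\bm U_0,\dots,\bm U_{k-1}$ be symmetric $m\times m$ matrices over $P$ such that $\deg\bm U_j\le j$ and $\bm U_0$ is invertible.
Put $\bm U_j=0$ for $j<0$, and let $\bm H=(\bm U_{a+b+1-k})_{0\le a,b<k}$.
Then $\bm H=\bm T^\top\bm K\bm T$, where $\det\bm T=1$, $\deg\bm T\le k$, and $\bm K$ is a real symmetric matrix with $\sig\bm K=\sig\bm H(0)$.
\end{lemma}
\begin{proof}
Let $\bm U(t)=\sum_j\bm U_jt^j$.
For a block vector $p=(p_a)$, let $\hat p(t)=\sum_ap_at^{k-1-a}$.
Then $p^\top\bm Hq$ is the coefficient of $t^{k-1}$ in $\hat p^\top\bm U\hat q$.
Define $\bm W_0=\bm I$ and
\begin{equation*}
\bm W_j=\frac12\bm U_0^{-1}\Bigl(\bm U_j-\sum_{0<i<j}\bm W_i^\top\bm U_0\bm W_{j-i}\Bigr)\qquad(0<j<k).
\end{equation*}
Then $\deg\bm W_j\le j$, and $\bm W(t)=\sum_j\bm W_jt^j$ satisfies $\bm U\equiv\bm W^\top\bm U_0\bm W\pmod{t^k}$.
Take for $\bm T$ the matrix of $\hat p\mapsto\bm W\hat p\bmod t^k$, and for $\bm K$ the block antidiagonal matrix with blocks $\bm U_0$.
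The signatures agree by evaluation at $x=0$.
\end{proof}

\begin{lemma}\label{lem:sosmod}
Let $F\in P$ be nonzero and of degree at most $k$.
Suppose that its irreducible factors are semidefinite and of degree at most $\delta$, and that $L=L(n,\delta)$ is finite.
Put $\chi=z^kF(x/z)\in P[z]$.
Then there are $y,w_1,\dots,w_l\in P[z]$ of degree at most $kL/2+3k+1$ such that $y$ is coprime to $\chi$ and
\begin{equation*}
(1-z)y^2\equiv w_1^2+\dots+w_l^2\pmod\chi.
\end{equation*}
\end{lemma}
\begin{proof}
Up to a real constant, $\chi=z^j\prod_\pi\tilde\pi$.
Here $j\le k$, the product runs over the at most $k/2$ irreducible factors $\pi$ of $F$ with multiplicity, and $\tilde\pi$ is the homogenization of $\pi$.
Homogenizing the relation in the definition of $L$, we find a sum $q_0^2+\dots+q_r^2$ divisible by $\tilde\pi$, with $\deg q_i\le L$ and $\tilde\pi\nmid q_0$.
Every other irreducible factor of $\chi$ divides $q_0+c\tilde\pi$ for at most one $c\in\bbR$.
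We may therefore assume that $q_0$ is coprime to $\chi$.
The product of these sums has the form $y^2+\sigma$ and is divisible by $\prod_\pi\tilde\pi$.
Here $y$ is coprime to $\chi$, $\deg y\le kL/2$, and $\sigma$ is a sum of squares of degree at most $kL$.

Let $a(z)$ be the Taylor polynomial of $\sqrt{1-z}$ of degree $2j$.
Then $1-z=a^2+z^{2j}b$ for a polynomial $b$ of degree at most $2j+1$.
With $b_\pm=(b\pm1)/2$, we have $b=b_+^2-b_-^2$, and hence
\begin{equation*}
(1-z)y^2=(ya)^2+(yz^jb_+)^2+\sigma(z^jb_-)^2-(y^2+\sigma)z^{2j}b_-^2.
\end{equation*}
The last term is divisible by $\chi$.
\end{proof}

\begin{theorem}\label{thm:matrix}
Let $\bm G$ be a symmetric $m\times m$ matrix over $P$ of degree at most $e$, where $e\ge2$, with $\det\bm G(0)\ne0$.
Suppose that the irreducible factors of $\det\bm G$ are semidefinite and of degree at most $\delta$, and that $L=L(n,\delta)$ is finite.
Then, for every commutative $P$-algebra $A$ that is free of rank $r$ and every linear functional $\lambda$ on $A$,
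\begin{equation*}
\bigl\lvert\sig_D(\lambda;\bm G)-\sig(\bm G(0))\sig_D(\lambda;1)\bigr\rvert\le\frac{10\,rn(me)^2L}{D}.
\end{equation*}
\end{theorem}
\begin{proof}
Let $\widetilde{\bm G}(z)=z^e\bm G(x/z)$, and let $\chi=\det\widetilde{\bm G}$.
The leading coefficient of $\widetilde{\bm G}$ in $z$ is the invertible real matrix $\bm G(0)$.
Hence
\begin{equation*}
W=P[z]^m/\widetilde{\bm G}P[z]^m
\end{equation*}
is a free $P$-module of rank $me$, which we identify with the vectors of degree less than $e$ in $z$.
Since $\widetilde{\bm G}$ is homogeneous, reduction modulo $\widetilde{\bm G}$ does not raise the total degree.
Multiplication by $w\in P[z]$ on $W$ therefore has degree at most $\deg w+e$.
It is injective if $w$ is coprime to $\chi$, because $\chi$ annihilates $W$ and the ideal $(w,\chi)$ contains a nonzero element of $P$.

Expand $\widetilde{\bm G}^{-1}=z^{-e}\sum_{j\ge0}\bm U_jz^{-j}$.
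The matrices $\bm U_j$ are symmetric, $\deg\bm U_j\le j$, and $\bm U_0=\bm G(0)^{-1}$.
We define symmetric $P$-bilinear forms on $W$ by
\begin{equation*}
\bm B(p,q)=\text{the coefficient of $z^{-1}$ in }p^\top\widetilde{\bm G}^{-1}q,
\qquad \bm B'(p,q)=\bm B((1-z)p,q),
\end{equation*}
and identify them with their Gram matrices.
Put $\kappa=2rmen/D$.
By Lemma~\ref{lem:cong}, a congruence of degree $e'$ between matrices of order at most $me$ changes $\sig_D(\lambda;\cdot)$ by at most $\kappa e'$.

\medskip\noindent\fbox{Step 1}
We have $\bm B=(\bm U_{a+b+1-e})_{0\le a,b<e}$.
Lemma~\ref{lem:hankel} and \eqref{eq:constant} give
\begin{equation}
\lvert\sig_D(\lambda;\bm B)-\sig(\bm B(0))\sig_D(\lambda;1)\rvert\le\kappa e. \label{eq:step1}
\end{equation}

\noindent\fbox{Step 2}
Let $W'\subseteq W$ consist of the vectors of degree less than $e-1$ in $z$.
The Gram matrix $\bm H$ of $\bm B'$ on $W'$ has the shape in Lemma~\ref{lem:hankel}, with $k=e-1$ and with $\bm U_{j-1}-\bm U_j$ in place of $\bm U_j$.
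Let $\bm E=(\widetilde{\bm G}(z)-\bm G)/(z-1)$.
This matrix polynomial has degree $e-1$ in $z$ and leading coefficient $\bm G(0)$.
Thus $(c,p)\mapsto\bm Ec+p$ is an isomorphism $P^m\oplus W'\to W$ of degree at most $e$.
In $W$ we have $(1-z)\bm Ec=\bm Gc$.
Consequently, for $q=\sum_{a<e}q_az^a$,
\begin{equation*}
\bm B'(\bm Ec,q)=\bm B(\bm Gc,q)=c^\top\bm G\,\bm G(0)^{-1}q_{e-1}.
\end{equation*}
This vanishes for $q\in W'$ and equals $c^\top\bm Gc'$ for $q=\bm Ec'$.
Hence the isomorphism transforms $\bm B'$ into $\bm G\oplus\bm H$, and
\begin{equation}
\lvert\sig_D(\lambda;\bm B')-\sig_D(\lambda;\bm G)-\sig(\bm H(0))\sig_D(\lambda;1)\rvert\le2\kappa e. \label{eq:step2}
\end{equation}
At $x=0$, multiplication by $z$ is nilpotent.
So the real form $\bm B(0)((1-\tau z)p,q)$ is nondegenerate for all $\tau\in[0,1]$, and
\begin{equation}
\sig\bm B(0)=\sig\bm B'(0)=\sig\bm G(0)+\sig\bm H(0). \label{eq:origin}
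\end{equation}

\noindent\fbox{Step 3}
Apply Lemma~\ref{lem:sosmod} with $F=\det\bm G$ and $k=me$.
Choose real symmetric matrices $\bm\Gamma_1,\dots,\bm\Gamma_l$ of some order $N$ that square to the identity and anticommute pairwise.
For example, take
\begin{equation*}
\bm\Gamma_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\bm I_2^{\otimes(l-i)}.
\end{equation*}
The map $\Theta=\sum_iw_i\bm\Gamma_i$ on $W^N$ is self-adjoint for $\bm B^{\oplus N}$, and $\Theta^2$ is multiplication by $(1-z)y^2$.
Therefore,
\begin{equation*}
\bm B^{\oplus N}(\Theta p,\Theta q)=(\bm B')^{\oplus N}(yp,yq).
\end{equation*}
Both $y$ and $1-z$ are coprime to $\chi$, so $\Theta$ and $y$ act injectively.
Their degrees are at most $meL/2+3me+1+e\le3meL$.
We apply Lemma~\ref{lem:cong} and divide by $N$ to obtain
\begin{equation}
\lvert\sig_D(\lambda;\bm B)-\sig_D(\lambda;\bm B')\rvert\le3\kappa meL. \label{eq:step3}
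\end{equation}
Note that the number of squares has disappeared from the estimate.

By \eqref{eq:step1}--\eqref{eq:step3}, the quantity in the theorem is at most $3\kappa e+3\kappa meL\le5\kappa meL$, as claimed.
\end{proof}

\section{Degree Bounds for Hilbert's 17th Problem}\label{sec:H17}
The main task in this section is to bound $L(n+1,d)$ in terms of $L(n,d^2)$.

The idea is as follows.
By Thom's lemma, the real roots of a univariate polynomial are distinguished by the signs of its derivatives.
Let $\theta$ be a real root and let $g$ range over the products of distinct derivatives.
Then the average over $g$ of $\sum_{\theta'}\operatorname{sign}(g(\theta)g(\theta'))$, where $\theta'$ runs over all real roots, equals $1$.
Each sum is, up to sign, the signature of a Hermite matrix.
We let a positive functional on a hypersurface without real points play the role of $\theta$.
Lemma~\ref{lem:thom} shows that the roots $\theta'\neq\theta$ still cancel approximately.
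Theorem~\ref{thm:matrix} shows that the Hermite matrices have truncated signature close to $0$.
In Lemma~\ref{lem:recursion}, these two facts contradict each other.

\subsection{Generic Hypersurfaces Without Real Points}\label{subsec:setup}
Let $f\in P[t]$ have total degree $d\ge2$ and be monic of degree $d$ in $t$.
We suppress $x$ from the notation and write $f^{(j)}$ for the $j$th derivative in $t$.
Define $b_{j,i}\in P[\theta,t]$, for $0\le j\le d$ and $0\le i\le d-j$, as the Bernstein coefficients of $f$ and their differences:
\begin{align}
f(\theta+y(t-\theta))&=\sum_{i=0}^db_{0,i}\binom diy^i(1-y)^{d-i},\nonumber\\
b_{j,i}+b_{j+1,i}&=b_{j,i+1}. \label{eq:table}
\end{align}
Each $b_{j,i}$ has degree at most $d$.
Differentiating $j$ times at $y=0$ and at $y=1$ gives
\begin{equation}
b_{j,0}=\frac{(d-j)!}{d!}(t-\theta)^jf^{(j)}(\theta),\qquad
b_{j,d-j}=\frac{(d-j)!}{d!}(t-\theta)^jf^{(j)}(t). \label{eq:ends}
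\end{equation}
Let $\calI$ be the set of all indices $(j,i)$ other than $(0,0)$ and $(0,d)$.
We call $f$ \emph{admissible} if the following conditions hold:
\begin{enumerate}[(a)]
\item $f>0$ on $\bbR^{n+1}$.
\item At $x=0$, the complex roots of $f$ are simple, and $b_{j,i}(\theta,t)\ne0$ for every $(j,i)\in\calI$ and every pair of distinct roots $\theta,t$.
\item The resultants $R_j=\Res_t(f,f^{(j)})\in P$ are squarefree for $1\le j<d$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
Every nonnegative polynomial in $P[t]$ of total degree $d\ge2$ that is monic of degree $d$ in $t$ is a limit of admissible polynomials of degree $d$.
\end{lemma}
The proof is a routine genericity argument and is given in the Appendix.

Fix an admissible $f$.
We put $f_1=(f(t)-f(\theta))/(t-\theta)$ and
\begin{equation*}
A=P[\theta]/(f(\theta)),\qquad A'=A[t]/(f_1).
\end{equation*}
These algebras are free over $P$, with bases $\theta^a$ and $\theta^at^b$, respectively, where $a<d$ and $b<d-1$.
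Reduction to these bases does not raise the total degree.
Hence multiplication by a polynomial of degree $k$ has degree at most $k+d-1$ on $A$ and at most $k+2d$ on $A'$.

After setting $x=0$ and complexifying, $A$ and $A'$ become the algebras of functions on the roots and on the ordered pairs of distinct roots.
An element that vanishes nowhere on these finite sets is regular, because its multiplication map has nonzero determinant.
By (b) and \eqref{eq:ends}, this applies to $f^{(j)}(\theta)\in A$ for $1\le j\le d$.
It also applies to $t-\theta$ and to $b_\alpha$, $\alpha\in\calI$, in $A'$.

\subsection{Thom's Lemma for Truncated Signatures}
For $J\subseteq\{1,\dots,d-1\}$, let $g_J=\prod_{j\in J}f^{(j)}$.
Its degree is at most $d(d-1)/2$.

\begin{lemma}\label{lem:thom}
For every linear functional $\lambda'$ on $A'$,
\begin{equation*}
\Bigl\lvert\,2^{1-d}\sum_J\sig_D\bigl(\lambda';g_J(\theta)g_J(t)\bigr)\Bigr\rvert\le\frac{30nd^6}{D}.
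\end{equation*}
\end{lemma}
\begin{proof}
Write $S(w)=\sig_D(\lambda';w)$ and $\kappa=2nd^2/D$.
For $w\in A'$ and regular $v$, Lemma~\ref{lem:cong} gives
\begin{equation}
\lvert S(wv^2)-S(w)\rvert\le\kappa(\deg v+2d). \label{eq:square}
\end{equation}
Suppose that $a,b$ have degree at most $d$ and that $c=a+b$ is regular.
The map $(p,q)\mapsto(p+bq,p-aq)$ is injective, and $a(p+bq)^2+b(p-aq)^2=cp^2+abcq^2$.
Hence
\begin{equation}
\lvert S(wa)+S(wb)-S(wc)-S(wabc)\rvert\le6d\kappa. \label{eq:witt}
\end{equation}

\medskip\noindent\fbox{Step 1}
Let $\Omega=\{\pm1\}^{\calI}$.
The characters $\epsilon^I=\prod_{\alpha\in I}\epsilon_\alpha$, for $I\subseteq\calI$, form a basis of the real functions on $\Omega$.
We define a linear functional $\mu$ on these functions by
\begin{equation*}
\mu(\epsilon^I)=S(b^I),\qquad b^I=\prod_{\alpha\in I}b_\alpha.
\end{equation*}
A \emph{coset} is a subset $Z\subseteq\Omega$ defined by equations of the form $\epsilon^I=\pm1$.
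Its indicator function $1_Z$ is a product of factors $(1\pm\epsilon^I)/2$, and is therefore an average of signed characters.

We say that $Z$ \emph{violates} a relation $b_\alpha+b_\beta=b_\gamma$ if $\epsilon_\alpha=\epsilon_\beta=-\epsilon_\gamma=\eta$ on $Z$ for a fixed sign $\eta$.
Likewise, $Z$ violates $b_\alpha=\pm b_\gamma$ if $\epsilon_\alpha=\mp\epsilon_\gamma=\eta$ on $Z$.
We claim that if a coset $Z$ violates a relation that holds in $A'$, then
\begin{equation}
\lvert\mu(1_Z)\rvert\le7d\kappa. \label{eq:violate}
\end{equation}
For a three-term relation, put $\rho=\epsilon_\alpha+\epsilon_\beta-\epsilon_\gamma-\epsilon_\alpha\epsilon_\beta\epsilon_\gamma$.
We apply \eqref{eq:witt} with $w=b^I$.
We then remove the repeated factors from each of the four terms by \eqref{eq:square}, with $\deg v\le3d$.
This yields $\lvert\mu(\rho\epsilon^I)\rvert\le26d\kappa$ for every $I$.
Since $1_Z=\eta\rho1_Z/4$, the claim follows by averaging.
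For a two-term relation, put $\rho=\epsilon_\alpha\mp\epsilon_\gamma$.
Then $\lvert\mu(\rho\epsilon^I)\rvert\le6d\kappa$ by \eqref{eq:square}, and $1_Z=\eta\rho1_Z/2$, so the claim follows again.

\medskip\noindent\fbox{Step 2}
Let $\Omega_0$ be the coset defined by $\epsilon_{j,0}=\epsilon_{j,d-j}$ for $1\le j<d$.
We partition $\Omega_0$ into at most $2d^3$ cosets, each of which violates a relation.

Call the sequence $(\epsilon_{j,i})_i$ the $j$th row of $\epsilon\in\Omega_0$.
Let $j\ge0$ be least such that each of the rows $j+1,\dots,d$ is constant.
Since row $d$ has one entry, $j<d$.
Let $\eta$ be the common sign in row $j+1$.
If $j\ge1$, then row $j$ is not constant and has equal ends.
If $j=0$, we complete row $0$ by writing $\eta$ in position $0$ and $-\eta$ in position $d$.
In both cases, row $j$ has $\eta$ in some position $i$ and $-\eta$ in position $i+1$.
Take the least such $i$.
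The positions $0,\dots,i$ then carry $a$ copies of $-\eta$ followed by $i+1-a$ copies of $\eta$, where $0\le a\le i<d$.

We group the elements of $\Omega_0$ according to $(j,\eta,a,i)$.
There are at most $2d^3$ nonempty classes.
A class is cut out of $\Omega_0$ by requiring that the rows after row $j$ be constant and by prescribing certain signs in rows $j$ and $j+1$.
It is therefore a coset.
It violates the relation \eqref{eq:table} with these $j$ and $i$.
Here, since $b_{0,0}=b_{0,d}=0$ in $A'$, that relation reads $b_{1,0}=b_{0,1}$ for $(j,i)=(0,0)$, and $b_{0,d-1}=-b_{1,d-1}$ for $(j,i)=(0,d-1)$.
By \eqref{eq:violate}, we conclude that $\lvert\mu(1_{\Omega_0})\rvert\le14d^4\kappa$.

\medskip\noindent\fbox{Step 3}
Expanding the indicator function gives
\begin{equation*}
\mu(1_{\Omega_0})=2^{1-d}\sum_JS\Bigl(\prod_{j\in J}b_{j,0}b_{j,d-j}\Bigr).
\end{equation*}
By \eqref{eq:ends}, the product equals $v^2g_J(\theta)g_J(t)$, where $v$ is a nonzero real multiple of a power of $t-\theta$ and $\deg v\le d^2/2$.
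By \eqref{eq:square}, deleting $v^2$ costs at most $d^4\kappa$.
The total is at most $15d^4\kappa=30nd^6/D$.
\end{proof}

\subsection{Induction on the Number of Variables}
\begin{lemma}\label{lem:recursion}
For all $n\ge1$ and $d\ge2$, we have $L(n+1,d)\le15nd^6L(n,d^2)$.
\end{lemma}
\begin{proof}
We may assume that $L=L(n,d^2)$ is finite.
Put $D=14nd^6L$.
Let $f$ be admissible of degree $d$, and let $V=\bigoplus_{a<d}P_D\theta^a\subseteq A$.
We first show that
\begin{equation}
\sum_iq_i^2=0\ \text{ in $A$, for some $q_i\in V$ that are not all zero.} \label{eq:relation}
\end{equation}
Suppose not.
By Lemma~\ref{lem:alt}, there is a functional $\lambda$ on $A$ with $\lambda(q^2)>0$ for all $q\in V\setminus\{0\}$.
This means that $\sig_D(\lambda;1)=d$.

Let $\res$ denote the coefficient of $t^{-1}$ in the expansion at $t=\infty$.
For each $J\subseteq\{1,\dots,d-1\}$, consider the Hermite matrix
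\begin{equation*}
\bm G_J=\Bigl(\res\frac{g_J(t)f'(t)\,t^{a+b}}{f(t)}\Bigr)_{0\le a,b<d}.
\end{equation*}
We check the hypotheses of Theorem~\ref{thm:matrix}.
Since $\res(w/f)$ is the coefficient of $t^{d-1}$ in the remainder of $w$ modulo $f$, the entries lie in $P$ and have degree at most $d(d-1)/2+2d-2\le d^2$.
The matrix $(\res(t^{a+b}/f))_{a,b}$ has determinant $\pm1$, so
\begin{equation*}
\det\bm G_J=\pm R_1\prod_{j\in J}R_j.
\end{equation*}
Each $R_j$ has degree at most $d^2$, and $R_j(0)\ne0$ by (b).
At a real point $x$, the value $R_j(x)$ is the product of the values of $f^{(j)}$ at the roots of $f$.
These roots form conjugate pairs by (a), so $R_j\ge0$.
By (c) and Lemma~\ref{lem:sign}, the irreducible factors of $\det\bm G_J$ are semidefinite.
Finally, at $x=0$ the algebra $\bbR[t]/(f)$ is a product of copies of $\bbC$.
Multiplication by a square root of $-1$ transforms $\bm G_J(0)$ into its negative, so $\sig\bm G_J(0)=0$.

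Let $\lambda_J(w)=\lambda(g_J(\theta)w)$.
Theorem~\ref{thm:matrix}, with $m=r=d$ and $e=\delta=d^2$, yields
\begin{equation}
\lvert\sig_D(\lambda_J;\bm G_J)\rvert\le10nd^7L/D. \label{eq:hermite_small}
\end{equation}

We now split off the root $\theta$.
Write $A[t]_{<k}$ for the polynomials over $A$ of degree less than $k$ in $t$.
We identify $A^d$ with $A[t]_{<d}$ and $A'$ with $A[t]_{<d-1}$.
The form in \eqref{eq:hermite_small} is
\begin{equation*}
\beta_J(p,q)=\lambda\Bigl(g_J(\theta)\res\frac{g_J(t)f'(t)\,pq}{f(t)}\Bigr).
\end{equation*}
Define $\Psi\colon A\oplus A'\to A^d$ by $\Psi(a,p)=af_1+(t-\theta)p$.
It has degree at most $2d\le d^2$.
It is injective, since the value of $\Psi(a,p)$ at $t=\theta$ is $af'(\theta)$.
Using $f(t)=(t-\theta)f_1$ in $A[t]$, we obtain
\begin{equation*}
\beta_J(\Psi(a,p),\Psi(a',p'))=\lambda(v_J^2aa')+\lambda'\bigl(g_J(\theta)g_J(t)pp'\bigr),
\end{equation*}
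where
\begin{equation*}
v_J=g_J(\theta)f'(\theta),\qquad\lambda'(w)=\lambda\Bigl(\res\frac{f'(t)(t-\theta)w}{f_1}\Bigr).
\end{equation*}
The functional $\lambda'$ is well defined on $A'$ and does not depend on $J$.
Multiplication by $v_J$ on $A$ is injective and has degree at most $d^2$.
Hence Lemma~\ref{lem:cong} gives
\begin{equation*}
\bigl\lvert\sig_D(\lambda_J;\bm G_J)-d-\sig_D\bigl(\lambda';g_J(\theta)g_J(t)\bigr)\bigr\rvert\le2nd^4/D.
\end{equation*}
We average over $J$ and use \eqref{eq:hermite_small}, Lemma~\ref{lem:thom}, and $dL\ge8$ to get
\begin{equation*}
d\le\frac{10nd^7L+30nd^6+2nd^4}{D}<\frac{14nd^7L}{D}=d.
\end{equation*}
This contradiction proves \eqref{eq:relation}.

Now let $\pi$ be a semidefinite irreducible polynomial in $n+1$ variables.
Since the claimed bound increases with $d$, we may assume that $\deg\pi=d$.
After a linear change of coordinates and a scaling, $\pi\in P[t]$ is monic of degree $d$ in $t$, and hence nonnegative.
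By Lemma~\ref{lem:generic}, it is a limit of admissible polynomials.
For each of them, \eqref{eq:relation} provides a positive semidefinite Gram matrix of trace $1$, indexed by the monomials $x^\alpha t^a$ with $|\alpha|\le D$ and $a<d$.
We pass to a convergent subsequence of these matrices.
Remainders modulo a monic polynomial depend continuously on the coefficients.
The limit is therefore a sum of squares $\sum_iq_i^2$ that is divisible by $\pi$, with $q_0\ne0$, say.
As $q_0$ has degree less than $d$ in $t$, it is not divisible by $\pi$.
Moreover, $\deg q_i\le D+d\le15nd^6L$.
\end{proof}

\begin{lemma}\label{lem:L}
For all $n\ge1$ and $d\ge2$, we have $L(n,d)\le d^{\,6\cdot2^n-n-10}$.
\end{lemma}
\begin{proof}
The exponents $a_n=6\cdot2^n-n-10$ satisfy $a_1=1$ and $a_{n+1}=2a_n+n+9$.
Since $15n\le2^{n+3}\le d^{n+3}$, the claim follows from \eqref{eq:base} and Lemma~\ref{lem:recursion}.
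\end{proof}

\begin{theorem}\label{thm:H17}
Let $d\ge2$, and let $f\in\bbR[x_1,\dots,x_n]$ be nonnegative on $\bbR^n$ and of degree at most $d$.
Then $f$ has a multiplier of degree at most $d^{\,6\cdot2^n}$.
\end{theorem}
\begin{proof}
We may assume that $f\ne0$.
Write $f=g^2f_0$ with $f_0$ squarefree.
Then $f_0$ is nonnegative, and a multiplier for $f_0$ is one for $f$.
After a translation, $f_0(0)>0$.
Put $D=6nd^2L(n,d)$.
By Lemma~\ref{lem:sign} and Theorem~\ref{thm:matrix}, with $m=r=1$ and $e=\delta=d$, every linear functional $\lambda$ on $P$ satisfies
\begin{equation*}
\lvert\sig_D(\lambda;f_0)-\sig_D(\lambda;1)\rvert\le\frac{10}{6}<2.
\end{equation*}
So no $\lambda$ makes both $\lambda(q^2)$ and $\lambda(-f_0q^2)$ positive definite on $P_D$.
By Lemma~\ref{lem:alt}, $\sigma f_0=\tau$ for sums of squares $\sigma,\tau$ of degree at most $2D$ that are not both zero.
Then $\sigma\ne0$, and $2D\le d^{n+5}L(n,d)\le d^{\,6\cdot2^n}$ by Lemma~\ref{lem:L}.
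\end{proof}

In particular, the failure of exactness found in \cite{Nishijima} disappears at an explicit level once the multiplier is left free.
\begin{corollary}
Let $(\mathbb E,\circ,\bullet)$ be a Euclidean Jordan algebra of dimension $n$.
A self-adjoint map $M$ on $\mathbb E$ is copositive over the symmetric cone $\{x^2\mid x\in\mathbb E\}$ if and only if $x^2\bullet M(x^2)$ has a homogeneous multiplier of degree at most $4^{\,6\cdot2^n}$.
\end{corollary}
\begin{proof}
Copositivity means that this quartic form is nonnegative, which follows from the existence of a multiplier.
For the converse, apply Theorem~\ref{thm:H17} and pass to the homogeneous components of lowest degree.
\end{proof}

\section{Degree Bounds for the Positivstellensatz}\label{sec:psatz}
In this section, $s\ge1$ and $d\ge2$, the constants implied by $O(\cdot)$ are absolute, and $g^J=\prod_{j\in J}g_j$.
We use two known facts about $s$ polynomials of degree at most $d$.
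\begin{enumerate}[(i)]
\item If they have $n$ variables, they attain at most $(sd)^{O(n)}$ sign vectors in $\{\pm1\}^s$ on $\bbR^n$~\cite{Warren}.
\item If they have $n+2$ variables and describe a semialgebraic set, then its projection to $\bbR^2$ is described by sign conditions on finitely many polynomials of degree at most $d^{O(n)}$~\cite[Theorem~14.16]{BPR}.
\end{enumerate}
Section~\ref{subsec:strict} gives a weak certificate for strict inequalities.
Section~\ref{subsec:penalty} turns it into \eqref{eq:psatz}.

\subsection{Systems of Strict Inequalities}\label{subsec:strict}
To keep the dependence on $s$ polynomial, we use random parity checks in the manner of Valiant and Vazirani~\cite{VV}.

\begin{lemma}\label{lem:strict}
Let $g_1,\dots,g_s\in P_d$ be nonzero polynomials that are not simultaneously positive at any point of $\bbR^n$.
Then $\sum_J\sigma_Jg^J=0$ for sums of squares $\sigma_J$ of degree at most $(sd)^{2^{O(n)}}$ with $\sigma_\emptyset\ne0$.
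\end{lemma}
\begin{proof}
Let $T\le(sd)^{O(n)}$ be the number of sign vectors in $\{\pm1\}^s$ attained by the $g_j$.
Each has a negative entry, so for a uniformly random $J$ the product $g^J$ is negative on it with probability $1/2$.
Let $m=\lfloor\log_2T\rfloor+1$.
By the union bound, there are products $k_1,\dots,k_m$ of the form $g^J$ such that
\begin{equation}
\min_ik_i(x)<0\quad\text{whenever }g_1(x)\cdots g_s(x)\ne0. \label{eq:hash}
\end{equation}

Consider the field $F=\bbR(x)(\sqrt{k_1},\dots,\sqrt{k_m})$.
After renumbering, there is $l\le m$ such that the products $\prod_{i\in I}\sqrt{k_i}$ with $I\subseteq\{1,\dots,l\}$ form a basis of $F$ over $\bbR(x)$.
The element $\theta=\sum_{i\le l}\sqrt{k_i}$ has $2^l$ distinct conjugates, so it generates $F$.
Its minimal polynomial
\begin{equation*}
\pi=\prod_{\epsilon\in\{\pm1\}^l}\Bigl(t-\sum_{i\le l}\epsilon_i\sqrt{k_i}\Bigr)\in P[t]
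\end{equation*}
is irreducible and has degree at most $2^msd\le(sd)^{O(n)}$.

We claim that $\pi$ is semidefinite.
For $i\le m$, write $\sqrt{k_i}=a_i(x,\theta)/b(x)$ with $a_i\in P[t]$ and $b\in P\setminus\{0\}$.
Then $\pi$ divides $a_i^2-k_ib^2$.
If $\pi$ were not semidefinite, Lemma~\ref{lem:sign} would give a real zero of $\pi$ at which $bg_1\cdots g_s\ne0$.
All $k_i$ would be nonnegative there, contrary to \eqref{eq:hash}.

By Lemma~\ref{lem:L}, we have $\sum_jq_j(x,\theta)^2=0$ in $F$, where $q_0(x,\theta)\ne0$ and $\deg q_j\le(sd)^{2^{O(n)}}$.
The coordinates $q_{j,I}$ of $q_j(x,\theta)$ in the above basis lie in $P$ and have degree at most $sd\deg q_j$.
Taking the coordinate of $1$ in the relation gives
\begin{equation*}
\sum_I\Bigl(\sum_jq_{j,I}^2\Bigr)k^I=0.
\end{equation*}
Choose $I_0$ with $q_{0,I_0}\ne0$, multiply by $k^{I_0}$, and absorb even powers of the $g_j$ into the squares.
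\end{proof}

\subsection{Exact Penalization}\label{subsec:penalty}
Let $\omega=1+\sum_ix_i^2$.
The next lemma provides the penalty.
It is a version of the effective \L{}ojasiewicz inequality~\cite{Solerno}, and we include the usual proof.

\begin{lemma}\label{lem:penalty}
Let $g_1,\dots,g_s,h\in P_d$, and suppose that $h\ne0$ vanishes wherever all $g_j$ are nonnegative.
Then there is a positive integer $M\le d^{O(n)}$ such that, for all sufficiently large $\alpha>0$, the polynomials
\begin{equation}
\tilde g_j=h^{2M}+\alpha\,\omega^{M(d+1)}g_j\qquad(j=1,\dots,s) \label{eq:penalized}
\end{equation}
are nonzero and are nowhere simultaneously positive.
\end{lemma}
\begin{proof}
Let $z=h^2/\omega^{d+1}$ and $v=\max_j(-g_j)$.
For $0<\epsilon\le\max z$, the set $\{z\ge\epsilon\}$ is compact and nonempty.
The minimum $\psi(\epsilon)$ of $v$ on it is positive and nondecreasing in $\epsilon$.
The point $(\epsilon,\psi(\epsilon))$ lies on the boundary of
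\begin{equation*}
\{(\epsilon,\delta)\mid\text{some $x$ satisfies }h^2\ge\epsilon\omega^{d+1}\text{ and }g_j\ge-\delta\text{ for all }j\}.
\end{equation*}
By fact (ii), it is a zero of one of finitely many nonzero polynomials $F(\epsilon,\delta)$ of degree at most some $M\le d^{O(n)}$.
After dividing by a power of $\delta$, we may assume that $F(\epsilon,0)$ is not identically zero.
For small $\epsilon$ with $\psi(\epsilon)\le1$, we then have
\begin{equation*}
c_1\epsilon^M\le\lvert F(\epsilon,0)\rvert=\lvert F(\epsilon,0)-F(\epsilon,\psi(\epsilon))\rvert\le c_2\psi(\epsilon)
\end{equation*}
with positive constants $c_1,c_2$.
By monotonicity, there is $c>0$ with $\psi(\epsilon)\ge c\epsilon^M$ on the whole range.
Thus $v\ge cz^M$ wherever $h\ne0$, and everywhere by continuity.
For $\alpha\ge1/c$, this gives $\min_j\tilde g_j\le0$ on $\bbR^n$.
Each $\tilde g_j$ is the zero polynomial for at most one $\alpha$.
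\end{proof}

\begin{theorem}\label{thm:psatz}
Let $g_1,\dots,g_s,h\in\bbR[x_1,\dots,x_n]$ have degree at most $d$, and suppose that $h$ vanishes wherever all $g_j$ are nonnegative.
Then there is an identity \eqref{eq:psatz} in which every term has degree at most $(sd)^{2^{O(n)}}$.
\end{theorem}
\begin{proof}
We may assume that $h\ne0$.
We follow the three steps described in Section~\ref{sec:intro}.

\medskip\noindent\fbox{Penalization}
Take $\tilde g_j$ as in \eqref{eq:penalized}.
Put $k=h^{2M}$ and $E=2M(d+1)+d$, so that $k$ and all $\tilde g_j$ have degree at most $E\le d^{O(n)}$.
By Lemma~\ref{lem:strict},
\begin{equation}
w^2+\sum_J\sigma_J\tilde g^J=0, \label{eq:weak}
\end{equation}
where $w\ne0$, the $\sigma_J$ are sums of squares, and $w^2$ and the $\sigma_J$ have degree at most some positive integer $\Delta\le(sd)^{2^{O(n)}}$.

\medskip\noindent\fbox{Substitution}
Let $\zeta=k/\omega^E$.
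For $a\in\bbR^n$, Taylor's formula gives
\begin{equation}
\omega^{E^2}\tilde g_j(x+\zeta a)=\alpha\,\omega^{E^2+M(d+1)}g_j+k\bigl(\omega^{E^2}+r_{j,a}\bigr), \label{eq:taylor}
\end{equation}
where
\begin{equation*}
r_{j,a}=\sum_{1\le|\gamma|\le E}\frac{a^\gamma}{\gamma!}\,(\partial^\gamma\tilde g_j)\,k^{|\gamma|-1}\omega^{E(E-|\gamma|)}.
\end{equation*}
The polynomial $r_{j,a}$ has degree at most $2E^2$ and tends to $0$ with $a$.
The polynomial $\omega^{E^2}$ has a positive definite diagonal Gram matrix in the monomials of degree at most $E^2$.
Hence $\omega^{E^2}+r_{j,a}$ is a sum of squares for all $j$ and all $a$ in a ball $U$ about the origin.

Put $Y=E\Delta+sE^2$.
Let $\calT$ be the convex cone of sums $\sum_J\tau_Jg^J$ in which the $\tau_J$ are sums of squares and every term has degree at most $4Y$.
Both terms on the right of \eqref{eq:taylor} have degree at most $2E^2+E$.
Also, $\omega^{E\Delta}\sigma_J(x+\zeta a)$ is a sum of squares of polynomials and has degree at most $(2E+1)\Delta$.
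We substitute $x+\zeta a$ for $x$ in \eqref{eq:weak} and multiply by $\omega^Y$.
Since $k$ is a square, we obtain
\begin{equation}
-\omega^Yw(x+\zeta a)^2\in\calT\qquad(a\in U). \label{eq:family}
\end{equation}

\noindent\fbox{Extraction}
Let $\nu=\deg w\le\Delta/2$, and let $w_\nu$ be the homogeneous component of $w$ of highest degree.
Choose $a$ with $w_\nu(a)\ne0$ and $\nu a\in U$.
The $\nu$th finite difference isolates this component:
\begin{equation*}
\sum_{i=0}^\nu(-1)^{\nu-i}\binom\nu i\,w(x+i\zeta a)=\nu!\,w_\nu(a)\,\zeta^\nu.
\end{equation*}
By Lagrange's identity, there is $c>0$ such that $c\sum_iw(x+i\zeta a)^2-\zeta^{2\nu}$ is a sum of squares of real linear combinations of the $w(x+i\zeta a)$.
After multiplication by $\omega^Y$, it is a sum of squares of polynomials and belongs to $\calT$.
Adding $c$ times \eqref{eq:family} at each of the points $0,a,\dots,\nu a$, we get
\begin{equation*}
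-\omega^{Y-2E\nu}k^{2\nu}\in\calT.
\end{equation*}
Finally, $\omega^{Y-2E\nu}-1$ is a sum of squares, so $-h^{4M\nu}=-k^{2\nu}\in\calT$.
Multiplying by $h^2$ gives \eqref{eq:psatz} with $N=2M\nu+1$ and with terms of degree at most $4Y+2d\le(sd)^{2^{O(n)}}$.
\end{proof}

Theorem~\ref{thm:psatz} covers the other usual forms of the Positivstellensatz, with a bound of the same shape.
An equation is a pair of opposite inequalities, which gives the real Nullstellensatz.
An infeasible system with strict inequalities or inequations is handled by taking $h$ to be the product of the polynomials that must not vanish.
If $f$ is nonnegative wherever all $g_j$ are, then adjoining $-f\ge0$ and taking $h=f$ gives $pf=f^{2N}+q$, with $p$ and $q$ of the form $\sum_J\sigma_Jg^J$.

\section{Final Remarks}\label{sec:remark}
We have reduced the degree bounds for Hilbert's 17th problem and for the Positivstellensatz from five exponentials to two.
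Once the degrees are fixed, the number of squares is bounded by the order of the Gram matrices.
Theorems~\ref{thm:H17} and~\ref{thm:psatz} are then first-order statements for given $n$, $s$, and $d$, and so they hold over every real closed field.
In one respect \cite{LPR} gives more: it constructs certificates, with nonnegative weights, over the ordered field of the coefficients.
Our argument does not address this.

For fixed $n$, our bounds are polynomial in the remaining parameters, but we do not claim that the exponents are optimal.
The second exponential arises only in Lemma~\ref{lem:recursion}, where passing to resultants squares the degree.
The lower bounds of \cite{BGP,GV} leave room for the following.

\begin{question}
Do Theorems~\ref{thm:H17} and~\ref{thm:psatz} hold with an exponent that is polynomial in $n$?
\end{question}

\section*{Appendix: Proof of Lemma~\ref{lem:generic}}
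Let $\pi$ be the given polynomial; its degree $d$ is even.
For $\epsilon>0$, the polynomial $(\pi+\epsilon(1+\sum_ix_i^2+t^2)^{d/2})/(1+\epsilon)$ is monic in $t$, and its homogenization is positive definite.
Thus (a) holds in a neighborhood of it.
It suffices to show that (b) and (c) hold together on a dense set of monic polynomials $f$ of total degree $d$.
Write $\varphi(t)=f(0,t)$.

Condition (b) says that a certain symmetric polynomial in the roots of $\varphi$ is nonzero, so it is Zariski open.
To see that it can be satisfied, let two of the roots be $0$ and $1$.
The Bernstein coefficients $b_{0,1},\dots,b_{0,d-1}$ can be chosen freely, and each $b_\alpha$ with $\alpha\in\calI$ is a nonzero linear form in them.
A generic choice makes all $b_\alpha$ nonzero, including the leading coefficient $b_{d,0}$, which we scale to $1$.
Hence no factor of that symmetric polynomial vanishes identically.

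For $1\le j<d$, consider the further condition that $\varphi^{(j)}$ has simple roots at which $\varphi$ takes distinct values.
It is also Zariski open.
For $j=1$, it holds for $t^d-dt$.
For $j\ge2$, it holds for any $\varphi$ whose $j$th derivative has simple roots, after adding a large multiple of $t$.

Take $f$ satisfying (b) and all these further conditions, and let $c$ be a new variable.
The polynomial $\Res_t(f+c,f^{(j)})\in P[c]$ has a nonzero constant leading coefficient in $c$ and is squarefree at $x=0$.
It is therefore squarefree in $P[c]$, and hence in $\bbR(c)[x]$.
In characteristic zero, squarefreeness is preserved under all but finitely many specializations of $c$.
So $f+c$ satisfies (b) and (c) for all sufficiently small real $c\ne0$.
\qed

\end{document}
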